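\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\vep}{\varepsilon}
\newcommand{\Bad}{\operatorname{Bad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\diag}{\operatorname{diag}}
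\newcommand{\Ptop}{P_{\mathrm{top}}}
\newcommand{\dimb}{\overline{\dim}_{\mathrm{box}}}

\begin{document}

\title[The mixed Littlewood conjecture]{The mixed Littlewood conjecture for typical pseudo-absolute values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mixed Littlewood conjecture of de Mathan and Teuli\'e asserts that $\inf_{q\ge1} q\,|q|_{\cD}\,\|q\alpha\|=0$ for every real number $\alpha$ and every pseudo-absolute value $|\cdot|_\cD$. We prove it, for all $\alpha$, whenever the ratios of consecutive terms of $\cD$ contain every finite word in two multiplicatively independent integers. This covers almost every sequence with ratios in $\{2,3\}$, a residual set of such sequences, and explicit examples. The proof bounds the topological pressure of the set of sequences that admit a counterexample by the pressure of the full shift minus a large deviations rate. We also treat Markov sequences and some sequences with unbounded ratios. The $p$-adic case remains open.
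\end{abstract}

\maketitle

\section{Introduction}

Let $\cD=(d_n)_{n\ge0}$ be a \emph{chain}, that is, a sequence with $d_0=1$ whose ratios $r_n=d_n/d_{n-1}$ are integers larger than one. The associated pseudo-absolute value of an integer $q\ge 1$ is
$$
|q|_\cD=\min\{1/d_n : d_n \text{ divides } q\}.
$$
When $d_n=p^n$ for a prime $p$, this is the $p$-adic absolute value. Write $\|x\|$ for the distance from $x$ to the nearest integer. By Dirichlet's theorem, for every real $\alpha$ there are infinitely many $q$ with $q\|q\alpha\|<1$, while for badly approximable $\alpha$ this quantity stays away from zero. The \emph{mixed Littlewood conjecture}, proposed by de Mathan and Teuli\'e \cite{MT}, predicts that for every chain
\begin{equation}\label{eq:MLC}
\inf_{q\ge1}\; q\,|q|_\cD\,\|q\alpha\|=0 \qquad\text{for all }\alpha\in\R .
\end{equation}

De Mathan and Teuli\'e proved that the infimum vanishes for quadratic irrationals when the ratios are bounded. Further classes of numbers, described by their continued fractions, were obtained in \cite{BDM,BBEK}. Einsiedler and Kleinbock \cite{EK} proved that the exceptions in the $p$-adic case form a set of Hausdorff dimension zero; see \cite{BPZ} for lower bounds on the size of this set should it be non-empty. Statements valid for all $\alpha$ are known when one is allowed \emph{two} absolute values. With $|q|_p|q|_{p'}$ in place of $|q|_\cD$ the conclusion follows from Furstenberg's theorem \cite{Fu} (see \cite{EK,BLMV}), and Harrap and Haynes \cite{HH} treated products $|q|_p|q|_\cD$ under arithmetic and growth conditions on $\cD$. In the opposite direction, the statement becomes false if one inserts the factor $\log q\log\log q$ \cite{BaV}, and the function field analogue of the $p$-adic case fails in characteristic three \cite{ANL}. We refer to \cite{Bu} for a survey. As far as we know, \eqref{eq:MLC} had not been established for any single chain.

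Our first aim is to prove \eqref{eq:MLC} for typical chains. We show that it holds as soon as the sequence of ratios contains every finite word in two multiplicatively independent integers, such as $2$ and $3$ (Theorem~\ref{thm:B}). In particular it holds almost surely if the ratios are chosen by tossing a coin, with no exceptional $\alpha$ at all. For ratios produced by an irreducible finite Markov chain, either the conjecture holds almost surely or it is equivalent to the case $d_n=a^n$ (Corollary~\ref{cor:markov}). Our second aim is to reach chains with unbounded ratios, among them some very regular ones (Theorem~\ref{thm:C}). We do not prove the conjecture for all chains, and in particular not for $d_n=p^n$.

The method comes from multifractal analysis. Bomfim and Varandas \cite{BV}, building on Kleptsyn, Ryzhov and Minkov \cite{KRM}, cover a set of deviating orbits by dynamical balls and weigh the balls with a Gibbs measure. They conclude that the pressure of the set is at most the pressure of the system minus a large deviations rate. We prove an inequality of this form in the \emph{space of chains} (Theorem~\ref{thm:A}). For a fixed $\alpha$, Furstenberg's theorem makes it exponentially unlikely that $d_1\alpha,\dots,d_k\alpha$ all stay away from zero modulo one. The difficulty is that a counterexample may be chosen after the chain, and for every chain there is an $\alpha$ with $\inf_n\|d_n\alpha\|>0$ \cite{Po,dM}. So the rate has to pay for the number of balls needed to cover all candidates. We show that this number has an arbitrarily small exponential growth rate once the beginning of the chain is taken into account. That step rests on Lindenstrauss's measure classification \cite{Li}, and adapts the argument of \cite{EK}, itself modelled on \cite{EKL}.

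Section~\ref{sec:statements} contains the definitions and the precise statements, and Section~\ref{sec:proofs} the proofs. Explicit chains and a limitation of the results are discussed in Section~\ref{sec:examples}.

\section{Statement of the main results}\label{sec:statements}

\subsection{Forbidden words and Gibbs measures}

For $0<\vep<1$ let
$$
\Bad(\vep)=\{\alpha\in\R : q\|q\alpha\|\ge\vep \text{ for all } q\ge1\}.
$$
This set is closed, $1$-periodic and free of rational numbers. We also regard it as a compact subset of $\T=\R/\Z$. Every $q$ can be written as $q=md_n$ with $m=q|q|_\cD$, and every integer $q=md_n$ satisfies $q|q|_\cD\le m$. Hence
\begin{equation}\label{eq:reform}
\inf_{q\ge1} q\,|q|_\cD\,\|q\alpha\|\ge\vep
\quad\Longleftrightarrow\quad
d_n\alpha\in\Bad(\vep)\ \text{ for all } n\ge0 .
\end{equation}
Such an $\alpha$ will be called an \emph{$\vep$-counterexample} for $\cD$.

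A \emph{word} is a finite sequence $w=(w_1,\dots,w_k)$ of integers $w_j\ge2$. We put $d_j(w)=w_1\cdots w_j$ and $d_0(w)=1$, and use the same notation for infinite sequences.

\begin{definition}
Fix $\vep$. A number $\alpha$ \emph{survives} the word $w=(w_1,\dots,w_k)$ if $d_j(w)\alpha\in\Bad(\vep)$ for all $0\le j\le k$. The word is \emph{$\vep$-forbidden} if no real number survives it. A chain $\cD$ \emph{contains} $w$ if there are indices $n_0<\dots<n_k$ with $d_{n_j}=w_j\,d_{n_{j-1}}$ for $1\le j\le k$.
\end{definition}

For instance, a chain contains every block of consecutive ratios. If $\cD$ contains $w$ and $\alpha$ is an $\vep$-counterexample, then $d_{n_0}\alpha$ survives $w$. Therefore
\begin{equation}\label{eq:criterion}
\text{a chain that contains an $\vep$-forbidden word for every $\vep$ satisfies \eqref{eq:MLC}.}
\end{equation}

Let $\cA$ be a finite set of integers larger than one and let $\sigma$ be the shift on $\cA^\N$. Each $\omega\in\cA^\N$ defines the chain $(d_n(\omega))_n$. Denote by $\Sigma_\vep\subset\cA^\N$ the set of $\omega$ whose chain has an $\vep$-counterexample. By compactness of $\T$, a sequence belongs to $\Sigma_\vep$ if and only if none of its prefixes is $\vep$-forbidden. Thus $\Sigma_\vep$ is closed, and $\sigma(\Sigma_\vep)\subset\Sigma_\vep$.

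Given a continuous potential $\phi:\cA^\N\to\R$, write $S_k\phi=\sum_{j<k}\phi\circ\sigma^j$. The topological pressure of a closed invariant set $\Sigma$ is
$$
P_\Sigma(\sigma,\phi)=\lim_{k\to\infty}\frac1k\log\sum_{w\in\cA^k,\ [w]\cap\Sigma\neq\emptyset}\exp\Big(\sup_{[w]}S_k\phi\Big),
$$
where $[w]$ is the cylinder of $w$. It equals $-\infty$ for the empty set, and we write $\Ptop(\sigma,\phi)$ when $\Sigma=\cA^\N$.

\begin{definition}
A $\sigma$-invariant probability $\nu$ is a \emph{Gibbs measure} for $\phi$ if there is $C\ge1$ such that
\begin{equation}\label{eq:gibbs}
C^{-1}\le\frac{\nu[w]}{\exp\big(S_k\phi(\omega)-k\Ptop(\sigma,\phi)\big)}\le C
\qquad\text{for all } k\ge1,\ w\in\cA^k,\ \omega\in[w].
\end{equation}
\end{definition}

The uniform Bernoulli measure is a Gibbs measure for $\phi=0$.

\subsection{The main results}

Let $U_\rho\subset\T$ be the closed $\rho$-neighborhood of $\Bad(\vep)$. For $\beta\in\T$ put
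$$
A_k(\beta)=\{\omega\in\cA^\N : d_j(\omega)\beta\in U_\rho\text{ for all } 0\le j\le k\},
$$
and consider the large deviations rate
\begin{equation}\label{eq:rate}
L_{\vep,\rho}=-\limsup_{k\to\infty}\frac1k\log\,\sup_{\beta\in\T}\nu\big(A_k(\beta)\big).
\end{equation}
In \eqref{eq:rate} the point $\beta$ is fixed before the chain is drawn. The first theorem says that the same rate controls counterexamples that depend on the chain. Recall that integers $a,b\ge2$ are \emph{multiplicatively independent} if $\log a/\log b\notin\Q$.

\begin{maintheorem}\label{thm:A}
Let $\cA$ be a finite set of integers larger than one and let $\nu$ be a Gibbs measure for a continuous potential $\phi$ on $\cA^\N$. Then, for all $0<\vep<1$ and $\rho>0$,
$$
P_{\Sigma_\vep}(\sigma,\phi)\le\Ptop(\sigma,\phi)-L_{\vep,\rho}.
$$
If $\cA$ has two multiplicatively independent elements, then $L_{\vep,\rho}>0$ for all small $\rho$, and so $P_{\Sigma_\vep}(\sigma,\phi)<\Ptop(\sigma,\phi)$.
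\end{maintheorem}

The pressure gap forces the existence of forbidden words, and this gives our main result.

\begin{maintheorem}\label{thm:B}
Let $a,b\ge2$ be multiplicatively independent integers. For every $0<\vep<1$ there is an $\vep$-forbidden word in the letters $a$ and $b$. Consequently, if a chain $\cD$ contains every finite word in these two letters, then
$$
\inf_{q\ge1}\;q\,|q|_\cD\,\|q\alpha\|=0\qquad\text{for every }\alpha\in\R.
$$
\end{maintheorem}

The hypothesis is typical for both measure and category.

\begin{maincorollary}\label{cor:typical}
\begin{enumerate}
\item Suppose that the ratios $r_n$ are independent and identically distributed, and that their law charges two multiplicatively independent integers. Then \eqref{eq:MLC} holds almost surely.
\item Suppose that the finite set $\cA$ has two multiplicatively independent elements. Then the sequences in $\cA^\N$ whose chain satisfies \eqref{eq:MLC} form a dense $G_\delta$ set, which has full measure for every ergodic invariant probability of full support.
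\end{enumerate}
\end{maincorollary}

For Markov sequences, the only cases left undecided are the geometric progressions in disguise.

\begin{maincorollary}\label{cor:markov}
Let $(s_n)_{n\ge0}$ be an irreducible Markov chain on a finite set, started at a fixed state $s_0$. Assign an integer $r(s)\ge2$ to each state, and let $\cD$ have ratios $r_n=r(s_n)$. Then either \eqref{eq:MLC} holds almost surely, or there is an integer $a\ge2$ such that, almost surely, $\cD$ has exactly the same counterexamples as the chain $(a^n)_n$.
\end{maincorollary}

The next result uses single large ratios instead of long words. It does not depend on Furstenberg's theorem.

\begin{maintheorem}\label{thm:C}
Let $\cD$ be a chain and $B\ge2$ an integer. Denote by $\mathcal R_n$ the set of integers $r$ such that $\cD$ contains a word $(v_1,\dots,v_n,r)$ with all $v_j\le B$. If
$$
\limsup_{R\to\infty}\frac{\log\#(\mathcal R_n\cap[1,R])}{\log R}=1\qquad\text{for every } n\ge1,
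$$
then $\cD$ satisfies \eqref{eq:MLC}.
\end{maintheorem}

The proofs also extend the theorem of Einsiedler and Kleinbock to every chain with bounded ratios. This extension is close to their argument, and we record it because it comes at no extra cost.

\begin{maincorollary}\label{cor:dim}
Suppose that, for some $B$, the chain $\cD$ contains arbitrarily long words with all letters at most $B$. Then the set of its $\vep$-counterexamples in $\T$ has box dimension zero for every $\vep$. In particular, the exceptions to \eqref{eq:MLC} have Hausdorff dimension zero.
\end{maincorollary}

All these results need long stretches of bounded ratios, which suggests the following problem.

\medskip
\noindent{\bf Question:} Do the exceptions to \eqref{eq:MLC} have Hausdorff dimension zero for every chain, for instance for $d_n=(n+1)!\,$?

\section{Proof of the main results}\label{sec:proofs}

Besides standard entropy theory we use two published theorems.

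\begin{theorem}[Furstenberg {\cite[Part IV]{Fu}}]\label{thm:fur}
If $a,b\ge2$ are multiplicatively independent integers and $\beta$ is irrational, then $\{a^ib^j\beta : i,j\ge0\}$ is dense in $\T$.
\end{theorem}

\begin{theorem}[Lindenstrauss {\cite[Theorem 1.1]{Li}}]\label{thm:lin}
Let $G=\SL_2(\R)\times G'$, where $G'$ is a finite product of algebraic groups over fields $\Q_p$, and let $\Gamma<G$ be a discrete subgroup with $\Gamma\cap G'$ finite. Let $\mu$ be a probability on $\Gamma\backslash G$ that is invariant under right multiplication by the diagonal subgroup of $\SL_2(\R)$. Assume that:
\begin{enumerate}
\item almost all ergodic components of $\mu$ for this subgroup have positive entropy;
\item $\mu$ is $G'$-recurrent, that is, for every Borel set $C$ and $\mu$-almost every $x\in C$ the set $\{l\in G' : xl\in C\}$ is unbounded.
\end{enumerate}
Then $\mu$ is a combination of algebraic measures invariant under $\SL_2(\R)$. In particular, $\mu$ is $\SL_2(\R)$-invariant.
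\end{theorem}

For $E\subset\T$ let $N(E,\delta)$ be the least number of arcs of length $\delta$ needed to cover $E$. The upper box dimension is $\dimb E=\limsup_{\delta\to0}\log N(E,\delta)/\log(1/\delta)$, with $\dimb\emptyset=0$. Throughout, $\vep$ is fixed and we assume $\Bad(\vep)\neq\emptyset$, since otherwise every word is $\vep$-forbidden and the assertions about $\vep$ are trivial.

\subsection{The survivors of a long word}

Fix an integer $B\ge2$ and consider the positions that survivors can occupy at the \emph{end} of a word of length $n$:
$$
E_n=\big\{d_n(w)\alpha \bmod 1 \;:\; w\in\{2,\dots,B\}^n,\ \alpha\text{ survives }w\big\}\subset\Bad(\vep).
$$

\begin{proposition}\label{prop:dim}
$\dimb E_n\to0$ as $n\to\infty$.
\end{proposition}

The proof occupies the rest of this subsection. We begin by translating the definition of $E_n$ into dynamics.

Let $Y=\SL_2(\Z)\backslash\SL_2(\R)$, identified with the space of unimodular lattices $\Z^2g$ of row vectors, and put
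$$
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u(\alpha)=\begin{pmatrix}1&0\\ \alpha&1\end{pmatrix},
\qquad\text{so that}\quad g_{-t}\,u(\alpha)\,g_t=u(e^{2t}\alpha).
$$
The lattice $\Z^2u(\alpha)$ depends only on $\alpha$ modulo one. Let $Q\subset Y$ be the set of lattices all of whose non-zero vectors have supremum norm at least $\sqrt\vep$. It is compact by Mahler's criterion. The vectors of $\Z^2u(\alpha)g_t$ are $(e^t(m+q\alpha),e^{-t}q)$ with $m,q\in\Z$. For $\alpha\in\Bad(\vep)$ and $q\ne0$ the product of the two coordinates has modulus at least $\vep$. Treating $q=0$ directly, we get
\begin{equation}\label{eq:dani}
\alpha\in\Bad(\vep)\quad\Longrightarrow\quad \Z^2u(\alpha)g_t\in Q\ \text{ for all } t\ge0 .
\end{equation}

Let $\mathcal O=\Z[1/B!]$, and take the following products over the primes $p\le B$:
$$
G'=\prod_p\PGL_2(\Q_p),\qquad K=\prod_p\PGL_2(\Z_p).
$$
Put $G=\SL_2(\R)\times G'$ and
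$$
\Gamma=\big\{\big((\det\gamma)^{-1/2}\gamma,\,[\gamma]\big) : \gamma\in\GL_2(\mathcal O),\ \det\gamma>0\big\},
\qquad X=\Gamma\backslash G,
$$
where $[\gamma]$ is the diagonal image of $\gamma$ in $G'$. If $[\gamma]\in K$, then a positive scalar multiple of $\gamma$ lies in $\SL_2(\Z)$. So $\Gamma$ meets the open subgroup $\SL_2(\R)\times K$ in the diagonal copy of $\SL_2(\Z)$. It follows that $\Gamma$ is discrete, and clearly $\Gamma\cap G'$ is trivial. Since $\Q$ has class number one, $G=\Gamma\cdot(\SL_2(\R)\times K)$. Therefore $X/K=Y$, and the projection
$$
\pi:X\to Y,\qquad \pi\big(\Gamma(g,\kappa)\big)=\Z^2g\quad(\kappa\in K),
$$
is proper and $\SL_2(\R)$-equivariant. The right actions of $\SL_2(\R)$ and $G'$ on $X$ commute. The matrix $-I\in\SL_2(\R)$ acts trivially, so invariance under the diagonal subgroup means invariance under the flow $(g_t)$.

For a positive integer $d$ with no prime factor above $B$, let $l_d=[\diag(1,d)]\in G'$. Then $l_{dd'}=l_dl_{d'}$, and $l_d$ leaves every compact subset of $G'$ as $d\to\infty$. For $\alpha\in\R$ put $x(\alpha)=\Gamma(u(\alpha),1)$. With $\tau=\frac12\log d$, the element of $\Gamma$ defined by $\diag(1,d)$ is $(g_{-\tau},l_d)$. Multiplying on the left by it gives
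\begin{equation}\label{eq:hecke}
x(\alpha)\,g_\tau=\Gamma\big(g_{-\tau}u(\alpha)g_\tau,\,l_d\big)=x(d\alpha)\,l_d .
\end{equation}

Let $\Omega=\{2,\dots,B\}^\N$. On $\Omega\times X$ consider the flow $(\omega,x)\mapsto(\omega,xg_t)$ and the continuous map
$$
F(\omega,x)=(\sigma\omega,\,x\,l_{\omega_1}),
$$
which commutes with the flow. Define
$$
Z_n=\big\{(\omega,x) : \pi\big(x\,l_{d_j(\omega)}\,g_t\big)\in Q\ \text{ for all } 0\le j\le n,\ t\ge0\big\},
$$
and let $Y_n\subset Q$ be the image of $Z_n$ under $(\omega,x)\mapsto\pi(x)$. Both sequences of sets are compact, decreasing and forward invariant under the flow. The set $Z_\infty=\bigcap_nZ_n$ satisfies $F(Z_\infty)\subset Z_\infty$, and by compactness it projects onto $Y_\infty=\bigcap_nY_n$.

We claim that
\begin{equation}\label{eq:EinY}
\beta\in E_n\quad\Longrightarrow\quad\Z^2u(\beta)\in Y_n .
\end{equation}
Indeed, suppose that $\alpha$ survives $w\in\{2,\dots,B\}^n$ and let $\beta=d_n(w)\alpha$. Choose $\omega\in\Omega$ beginning with the reversed word $(w_n,\dots,w_1)$. For $j\le n$ we have $\beta=d_j(\omega)\alpha_j$, where $\alpha_j=d_{n-j}(w)\alpha\in\Bad(\vep)$. By \eqref{eq:hecke},
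$$
x(\beta)\,l_{d_j(\omega)}\,g_t=x(\alpha_j)\,g_{t+\tau}\qquad\text{with }\tau=\tfrac12\log d_j(\omega)\ge0 .
$$
By \eqref{eq:dani} this point projects into $Q$ for all $t\ge0$. So $(\omega,x(\beta))\in Z_n$, which proves \eqref{eq:EinY}.

\begin{lemma}\label{lem:zero}
Every flow-invariant probability carried by $Y_\infty$ has zero entropy.
\end{lemma}

\begin{proof}
Write $h(\cdot)$ for the entropy of the time-one map, which is an affine function of the measure. We use three standard facts about flow-invariant probabilities.
\begin{enumerate}
\item[(a)] For $\mu$ on $X$ and $l\in G'$, the translate $\mu l$ has the same entropy as $\mu$. This holds because $l$ commutes with the flow.
\item[(b)] For $\mu$ on $X$ one has $h(\pi_*\mu)=h(\mu)$. Indeed, $X$ is the inverse limit of the spaces $X/K'$ over open subgroups $K'<K$, and each map $X/K'\to Y$ is at most $[K:K']$-to-one.
\item[(c)] Entropy is upper semicontinuous on the measures carried by $Q$. Indeed, they are carried by a compact hyperbolic set of the flow, on which the time-one map is entropy expansive \cite{Bo,Mi}.
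\end{enumerate}

Suppose that $\lambda$ is a flow-invariant probability on $Y_\infty$ with $h(\lambda)>0$. Lift it to a probability on $Z_\infty$, average the lift over the times $t\in[0,T]$, and take a limit point as $T\to\infty$. This yields a flow-invariant probability $m_0$ on $Z_\infty$ that projects to $\lambda$. By (b), its marginal on $X$ has entropy $h(\lambda)$.

The map $F$ does not change the entropy of the marginal on $X$. To see this, let $m$ be flow-invariant, put $c_r=m\{\omega_1=r\}$, and for $c_r>0$ let $\mu_r$ be the marginal of $m$ conditioned on $\{\omega_1=r\}$. Each $\mu_r$ is flow-invariant, because the flow does not move $\omega$. The marginals of $m$ and $F_*m$ are $\sum_rc_r\mu_r$ and $\sum_rc_r(\mu_rl_r)$, and they have equal entropy by (a).

Let $m$ be a limit point of the averages $\frac1J\sum_{j<J}F^j_*m_0$. It is carried by $Z_\infty$ and is invariant under both $F$ and the flow. Its marginal $\mu$ on $X$ satisfies $h(\mu)\ge h(\lambda)>0$, by (b) and (c).

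Let $X_+$ be the Borel set of points of $X$ whose forward orbit under the flow is generic for an ergodic probability of positive entropy. It is invariant under the flow and, by (a), under $G'$. Since $h(\mu)$ is the average of the entropies of the ergodic components, $\mu(X_+)>0$. Moreover $F^{-1}(\Omega\times X_+)=\Omega\times X_+$. So the normalized restriction $m_+$ of $m$ to $\Omega\times X_+$ is still invariant under $F$ and the flow. Its marginal $\mu_+$ satisfies hypothesis (1) of Theorem~\ref{thm:lin}.

To check hypothesis (2), let $C\subset X$ be a Borel set and apply Poincar\'e's recurrence theorem to $F$, $m_+$ and $\Omega\times C$. For $m_+$-almost every $(\omega,x)$ with $x\in C$, there are infinitely many $j$ with $x\,l_{d_j(\omega)}\in C$. As $d_j(\omega)\ge2^j$, these elements of $G'$ form an unbounded set. Hence $\mu_+$ is $G'$-recurrent.

By Theorem~\ref{thm:lin}, $\pi_*\mu_+$ is invariant under $\SL_2(\R)$, so its support is the whole non-compact space $Y$. This is absurd, since it is carried by $Q$.
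\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dim}]
We may assume $Y_\infty\ne\emptyset$, for otherwise $Y_n$ and $E_n$ are empty for large $n$. Let $f(y)=yg_1$. Averaging an $f$-invariant measure over the times $t\in[0,1]$ gives a flow-invariant measure with the same entropy. So Lemma~\ref{lem:zero} and the variational principle show that $f|_{Y_\infty}$ has zero topological entropy.

Since $Q$ is compact and the action on $Y$ is locally free, there is $0<c<1/2$ such that $yu(s)\ne y$ whenever $y\in Q$ and $0<|s|\le c$. By compactness again, there is $c'>0$ such that
\begin{equation}\label{eq:sep}
\operatorname{dist}(y,yu(s))\ge c'\qquad\text{for } y\in Q \text{ and } e^{-2}c\le|s|\le c .
\end{equation}
Fix a finite cover $\cU$ of $Q$ by open subsets of $Y$ of diameter less than $c'$. For $n\le\infty$ let $M_k(n)$ be the least number of elements of $\cU^k=\bigvee_{j<k}f^{-j}\cU$ needed to cover $Y_n$. Forward invariance makes $\log M_k(n)$ subadditive in $k$, so
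$$
h_n:=\lim_{k\to\infty}\tfrac1k\log M_k(n)=\inf_k\tfrac1k\log M_k(n),
$$
and $h_\infty=0$. For fixed $k$, an open cover of $Y_\infty$ also covers $Y_n$ for all large $n$. Hence $\limsup_nh_n\le\frac1k\log M_k(\infty)$ for every $k$, and so $h_n\to0$.

Now let $\beta$ and $\beta+s$ belong to $E_n$, with $ce^{-2k}\le|s|\le c$. Choose $0\le j<k$ with $e^{-2}c\le e^{2j}|s|\le c$. Since
$$
\Z^2u(\beta+s)g_j=\Z^2u(\beta)g_j\,u(e^{2j}s),
$$
\eqref{eq:dani} and \eqref{eq:sep} show that $\Z^2u(\beta)$ and $\Z^2u(\beta+s)$ do not lie in a common element of $\cU^k$. Thus, inside an arc of length $c$, the points of $E_n$ whose lattices lie in a given element of $\cU^k$ form a set of diameter at most $ce^{-2k}$. Together with \eqref{eq:EinY}, this gives
$$
N(E_n,ce^{-2k})\le\lceil1/c\rceil\,M_k(n).
$$
Therefore $\dimb E_n\le h_n/2$, which tends to zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

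The first lemma is the covering step. It corresponds to \cite[Lemma 3.1]{BV}: a deviation seen at one point persists, slightly weakened, on the whole dynamical ball around it.

\begin{lemma}\label{lem:cover}
Let $E\subset\T$ be non-empty and $\rho>0$. Let $\cW$ be a finite set of words, in each of which the product of the letters is at most $M$, and let $\theta$ be a finite measure on $\cW$. Then
\begin{multline*}
\theta\{w\in\cW : \text{some point of $E$ survives } w\}\\
\le N(E,\rho/M)\cdot\sup_{\beta\in E}\theta\{w\in\cW : d_j(w)\beta\in U_\rho\text{ for all } j\}.
\end{multline*}
\end{lemma}

\begin{proof}
Take a minimal cover of $E$ by arcs of length $\rho/M$, and select a point of $E$ in each arc. Suppose that $\beta'\in E$ survives $w$, and let $\beta$ be the point selected in an arc containing $\beta'$. Then $\|d_j(w)\beta-d_j(w)\beta'\|\le\rho$, and so $d_j(w)\beta\in U_\rho$, for all $j$. Summing over the selected points gives the bound.
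\end{proof}

The second lemma is the large deviations estimate.

\begin{lemma}\label{lem:LD}
If $\cA$ contains multiplicatively independent integers $a$ and $b$, then $L_{\vep,\rho}>0$ for all small $\rho$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:fur}, the open sets $O_{i,j}=\{y\in\T:\|a^ib^jy\|<\vep/2\}$ cover the compact set $\Bad(\vep)$. So there is $m\ge1$ such that those with $i+j\le m$ already cover it. They also cover $U_\rho$ if $\rho<\vep/2$ is small enough. On the other hand, every $y\in U_\rho$ satisfies $\|y\|\ge\vep-\rho>\vep/2$. Hence for each $y\in U_\rho$ there is a word $v(y)\in\cA^m$ such that $d_j(v(y))\,y\notin U_\rho$ for some $j\le m$.

By the Gibbs property \eqref{eq:gibbs}, there is $0<\kappa<1$ such that $\nu[wv]\ge\kappa\,\nu[w]$ for all words $w$ over $\cA$ and all $v\in\cA^m$. Fix $\beta\in\T$. The set $A_k(\beta)$ is a union of cylinders $[w]$ with $w\in\cA^k$. For each of them, $y=d_k(w)\beta$ lies in $U_\rho$, and the subcylinder $[w\,v(y)]$ is disjoint from $A_{k+m}(\beta)$. Therefore
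$$
\nu\big(A_{k+m}(\beta)\big)\le(1-\kappa)\,\nu\big(A_k(\beta)\big).
$$
Since $m$ and $\kappa$ do not depend on $\beta$, we obtain $L_{\vep,\rho}\ge-\frac1m\log(1-\kappa)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We may assume $\Sigma_\vep\neq\emptyset$. Take $B=\max\cA$, so that the sets $E_n$ are non-empty. Let $W_k\subset\cA^\N$ be the set of sequences whose prefix of length $k$ is not $\vep$-forbidden.

If $\alpha$ survives the first $n+k$ letters of $\omega$, then $d_n(\omega)\alpha$ belongs to $E_n$ and survives the first $k$ letters of $\sigma^n\omega$. Apply Lemma~\ref{lem:cover} with $E=E_n$, $\cW=\cA^k$, $M=B^k$ and $\theta\{w\}=\nu[w]$. As $\nu$ is invariant,
$$
\nu(W_{n+k})\le N(E_n,\rho B^{-k})\,\sup_{\beta\in\T}\nu\big(A_k(\beta)\big).
$$
Letting $k\to\infty$ with $n$ fixed, we find
$$
\limsup_{k\to\infty}\frac1k\log\nu(W_k)\le\dimb E_n\cdot\log B-L_{\vep,\rho}.
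$$
The left-hand side does not depend on $n$. By Proposition~\ref{prop:dim} it is at most $-L_{\vep,\rho}$.

Every cylinder of length $k$ that meets $\Sigma_\vep$ is contained in $W_k$. So \eqref{eq:gibbs} gives
$$
\sum_{w\in\cA^k,\ [w]\cap\Sigma_\vep\ne\emptyset}\exp\Big(\sup_{[w]}S_k\phi\Big)\le C\,e^{k\Ptop(\sigma,\phi)}\,\nu(W_k),
$$
and hence $P_{\Sigma_\vep}(\sigma,\phi)\le\Ptop(\sigma,\phi)-L_{\vep,\rho}$. The positivity of the rate is Lemma~\ref{lem:LD}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

Apply Theorem~\ref{thm:A} with $\cA=\{a,b\}$, $\phi=0$ and the uniform Bernoulli measure. The set $\Sigma_\vep$ has topological entropy less than $\log2$, so some $\omega\in\{a,b\}^\N$ lies outside it. A prefix of this $\omega$ is then $\vep$-forbidden. A chain containing all words in $a$ and $b$ therefore contains an $\vep$-forbidden word for every $\vep$, and \eqref{eq:criterion} applies. \qed

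\subsection{Proof of Corollaries~\ref{cor:typical} and~\ref{cor:markov}}

In each of the two measure-theoretic statements of Corollary~\ref{cor:typical}, every word in the two independent letters has positive probability. By ergodicity, almost surely all these words occur as blocks of consecutive ratios, and Theorem~\ref{thm:B} applies. The set of sequences in $\cA^\N$ satisfying \eqref{eq:MLC} is the complement of $\bigcup_{k\ge2}\Sigma_{1/k}$, hence a $G_\delta$ set. It is dense because it has full measure for the uniform Bernoulli measure.

For Corollary~\ref{cor:markov}, define the weight of an admissible path $t_0\to t_1\to\dots\to t_k$ to be $r(t_1)\cdots r(t_k)$. Suppose first that two loops at $s_0$ have multiplicatively independent weights $a$ and $b$. Almost surely the trajectory runs through every finite concatenation of these two loops. Then $\cD$ contains every word in $a$ and $b$, and Theorem~\ref{thm:B} gives \eqref{eq:MLC}.

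Otherwise the weights of all loops at $s_0$ are powers of a single integer $a\ge2$. For each state $s$ fix a path from $s$ to $s_0$, of weight $u_s$. Then $d_nu_{s_n}=a^{k_n}$, where $k_n\to\infty$ and $|k_{n+1}-k_n|$ is bounded. So there is a finite set of positive rationals such that each $d_n$ is one of them times a power of $a$, and each $a^k$ with $k\ge0$ is one of them times some $d_n$. For positive integers $u,v$ we have
\begin{equation}\label{eq:rational}
\tfrac uv\,\Bad(\vep)\subset\Bad\big(\tfrac{\vep}{uv}\big),
\end{equation}
because $|q\frac uv\alpha-m|=|qu\alpha-mv|/v\ge\vep/(quv)$ for $\alpha\in\Bad(\vep)$. By \eqref{eq:reform}, the two chains have the same counterexamples. \qed

\subsection{Proof of Theorem~\ref{thm:C}}

We first recall why $s:=\dimb\Bad(\vep)$ is smaller than one. We claim that every interval $J$ of length $\ell\le1$ contains an open interval of length $\vep^2\ell/3$ disjoint from $\Bad(\vep)$. This is clear if the middle third of $J$ misses $\Bad(\vep)$. Otherwise, let $\beta\in\Bad(\vep)$ lie in the middle third and put $T=(6/(\vep\ell))^{1/2}$. Dirichlet's theorem gives $1\le q\le T$ and $m\in\Z$ with $|q\beta-m|<1/T$. Then $q>\vep T$, and so $|\beta-m/q|<\ell/6$. The open interval of radius $\vep/T^2=\vep^2\ell/6$ around $m/q$ lies in $J$ and misses $\Bad(\vep)$, which proves the claim. Fixing an integer $M>9/\vep^2$ and subdividing repeatedly into $M$ equal parts, we get $N(\Bad(\vep),M^{-k})\le(M-1)^k$. Hence $s<1$.

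Choose $\eta>0$ with $s+3\eta<1$. By Proposition~\ref{prop:dim} there is $n$ with $\dimb E_n<\eta$. For all large $R$,
$$
N(E_n,R^{-2})\le R^{2\eta}\qquad\text{and}\qquad N(\Bad(\vep),R^{-1})\le R^{s+\eta}.
$$
Take $\rho=1/R$. Then $U_\rho$ is covered by at most $R^{s+\eta}$ arcs of length $3/R$. For $\beta\in E_n\subset\Bad(\vep)$, the points $r\beta$ with $1\le r\le R$ are $\vep/R$-separated in $\T$. So at most $(3/\vep+1)R^{s+\eta}$ of them lie in $U_\rho$. Apply Lemma~\ref{lem:cover} to the one-letter words $2\le r\le R$, with the counting measure and $M=R$. It gives
$$
\#\{2\le r\le R : rE_n\cap\Bad(\vep)\ne\emptyset\}\le(3/\vep+1)\,R^{s+3\eta},
$$
a bound that is trivially true if $E_n$ is empty.

Since $s+3\eta<1$, the hypothesis provides $r\in\mathcal R_n$ with $rE_n\cap\Bad(\vep)=\emptyset$. The chain contains a word $(v_1,\dots,v_n,r)$ with all $v_j\le B$. If $\alpha$ survived it, then $\beta=v_1\cdots v_n\alpha$ would lie in $E_n$ and satisfy $r\beta\in\Bad(\vep)$, which is impossible. So this word is $\vep$-forbidden. As $\vep$ is arbitrary, \eqref{eq:criterion} applies. \qed

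\subsection{Proof of Corollary~\ref{cor:dim}}

Given $n$, the chain contains a word of length $n$ with letters at most $B$. Let $d$ be the term of the chain at which this word ends. Every $\vep$-counterexample $\alpha$ satisfies $d\alpha\in E_n$. The preimage of $E_n$ under multiplication by $d$ is a finite union of rescaled copies of $E_n$, so it has the same upper box dimension. Now let $n\to\infty$ and use Proposition~\ref{prop:dim}. \qed

\section{Examples and applications}\label{sec:examples}

\subsection{An explicit chain with ratios $2$ and $3$}

List all finite words in the letters $2,3$ by length and then lexicographically, and concatenate them:
$$
2\,|\,3\,|\,2,2\,|\,2,3\,|\,3,2\,|\,3,3\,|\,2,2,2\,|\,\cdots
$$
The chain with these ratios is $1,2,6,12,24,48,144,432,\dots$ By Theorem~\ref{thm:B}, it satisfies the mixed Littlewood conjecture for every real number.

\subsection{Continued fractions of multiples}

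An irrational number whose partial quotients $a_1,a_2,\dots$ are at most $H$ belongs to $\Bad(1/(H+2))$. So Theorem~\ref{thm:B} has the following finite form. For every $H$ there are integers $1=d_0<d_1<\dots<d_k$, each twice or three times the previous one, such that for \emph{every} irrational $\alpha$ one of the numbers $d_0\alpha,\dots,d_k\alpha$ has a partial quotient $a_i>H$ with $i\ge1$. Our proof gives no bound on $k$ in terms of $H$, because Proposition~\ref{prop:dim} is obtained by compactness.

\subsection{Sparse perturbations of the $p$-adic chain}

Let $p\ne p'$ be primes. For each $k\ge2$, Theorem~\ref{thm:B} provides a $(1/k)$-forbidden word in the letters $p^k$ and $p^{k-1}p'$. Replace these letters by the blocks $(p,\dots,p)$ and $(p,\dots,p,p')$ of length $k$. Then concatenate the resulting words for $k=2,3,\dots$, separating them by runs of $p$ as long as we please. By \eqref{eq:criterion}, the chain with these ratios satisfies \eqref{eq:MLC}. All its ratios equal $p$, except at a set of positions whose gaps tend to infinity. The counting function of this set can be kept below any prescribed positive function tending to infinity.

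\subsection{Chains with unbounded ratios}

Let $p_k$ be the $k$-th prime. Take as ratios a run of $k$ twos followed by $p_k$, successively for $k=1,2,\dots$:
$$
2,\mathbf 2\,|\,2,2,\mathbf 3\,|\,2,2,2,\mathbf 5\,|\,2,2,2,2,\mathbf 7\,|\,\cdots
$$
With $B=2$, the set $\mathcal R_n$ contains all primes $p_k$ with $k\ge n$. So Theorem~\ref{thm:C} shows that this chain satisfies \eqref{eq:MLC}. The same is true if the primes are replaced by all integers $r\ge2$, or if the runs of twos are replaced by arbitrary words with bounded letters whose lengths tend to infinity.

\subsection{Dependence of the pressure gap on $\vep$}

For $\cA=\{2,3\}$ and $\phi=0$, a gap in Theorem~\ref{thm:A} that is uniform in $\vep$ would prove the conjecture for the chain $(6^n)_n$. Indeed, suppose that $\alpha$ is an $\vep$-counterexample for that chain. Let $\omega$ be any concatenation of words of length $2m$, each having exactly $m$ twos and $m$ threes. Every $d_n(\omega)$ is a power of $6$ times an integer at most $3^m$. By \eqref{eq:rational}, $\omega\in\Sigma_{\vep3^{-m}}$. Hence the topological entropy of $\Sigma_{\vep3^{-m}}$ is at least $\frac1{2m}\log\binom{2m}{m}$, which tends to $\log2$. So the null set of exceptional chains in Corollary~\ref{cor:typical} cannot be shown to have less than full entropy without also settling the case $d_n=6^n$.

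\end{document}
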